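\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{THEOREM}[section]
\newtheorem{Lemma}{Lemma}[section]
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Condensation as Percolation]{{\bf Bose-Einstein Condensation in a Random\\ Potential as Continuum Percolation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the one-particle density matrix of the ground state of weakly interacting lattice
bosons in a Gaussian random potential, in every dimension, at the densities where a condensate
first becomes appreciable. The thermodynamic limit is taken at fixed coupling $g$ and fixed
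disorder, and $g$ tends to zero afterwards. The particles occupy rare deep wells. Two wells are
asymptotically phase coherent if a chain of wells with tunnelling amplitudes above $g^2$ joins
them, and incoherent otherwise. As a consequence, the condensate fraction at density $\rho$
converges to $\theta(\rho/\rho_*)$, where $\theta$ is the percolation probability of the Gilbert
graph and $\rho_*$ is explicit. In dimensions $d\geq2$ this gives both the threshold and the order
parameter of the transition from a fragmented gas to a condensate.
\end{abstract}

\maketitle

\section{Introduction}

A dilute, weakly repulsive Bose gas in a random potential is expected to break up into lakes with
independent phases, and to form a condensate only above a threshold density \cite{FWGF,Lugan,Shk,FNP}.
It has been argued that the transition is a kind of percolation \cite{Zhou}. Seiringer, Yngvason
and Zagrebnov \cite{SYZ} proved that a one-dimensional gas among Poisson scatterers shows complete
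Bose-Einstein condensation (BEC) if the particle number tends to infinity in a fixed trap. They
pointed out that the fragmented regimes predicted in \cite{Lugan} are not seen in this limit. This
leaves open where the passage from fragmentation to condensation takes place, and how much of the
gas condenses on the way.

In this paper we answer both questions for the Bose-Hubbard model with Gaussian disorder, in the
thermodynamic limit and to leading order at weak coupling $g$. The condensate fraction at density
$\rho$ is asymptotically $\theta(\rho/\rho_*)$. Here $\theta$ is the percolation probability of a
Poisson process whose points are joined when their $\ell^1$ distance is at most one, and
\beq\label{rhostar}
\rho_*\sim\frac{\sigma}{g\sqrt{2d\ln\ln g^{-1}}}\left(\frac{\ln\ln\ln g^{-1}}{4\ln g^{-1}}\right)^{d}
\eeq
for disorder of variance $\sigma^2$. We also identify the one-particle density matrix, uniformly in
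the distance between its two arguments. Each finite cluster of wells carries a fragment of its own,
and the infinite cluster carries the condensate.

The results are stated in Section 2. Section 3 contains the many-body part of the proof and treats
a fixed potential. It bounds the density matrix from below by a ratio of partition functions of
integer flows, with no loss in the constant and uniformly in the volume. Section 4 brings in the
random potential and proves matching upper and lower bounds. The first appendix gives a general
inequality for integer flows, and the second collects the probabilistic facts that we use.

Earlier rigorous work on interacting bosons in random potentials concerns traps, or couplings that
vanish as the volume grows \cite{SYZ,KMSY,KPS,BKP,BKPS}, or the Tonks-Girardeau gas, which reduces to
free fermions \cite{SW}. Closest to our question is \cite{BKPS}, which proves a change in the type of
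condensation into one-particle eigenstates as a volume dependent coupling is increased. In the present
work the coupling is fixed while the volume grows, and the order parameter is computed through the
transition. The heuristic estimates of \cite{Shk,FNP}, made for continuum models, give a critical
density proportional to $1/g$, at which tunnelling between lakes ceases to be small. In our model
coherence sets in much earlier, at tunnelling amplitude $g^{2+o(1)}$.

Closest to our method are the recent preprints \cite{OAI}, which announce BEC in the thermodynamic
limit for the homogeneous dilute gas in three dimensions. As is done there, we average a change of
measure over random routes, lead the routes around bad regions, and estimate a second moment. This
idea goes back to \cite{BPP,PS,AMMSS,GaSp}, and was applied to the XY model on percolation clusters in
\cite{DG}. The further steps needed here are a lower bound on the number of tunnelling events during
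times of length almost $1/g$, the reduction to flows, and a second moment bound for routes in
space-time. The first two give the sharp threshold. The last covers $d=2$ and gives the exact
condensate fraction.

\section{The Many-Body Model and BEC}

Let $\Lambda=(\Z/L\Z)^d$, $d\geq1$, with graph distance $|x-y|$, and write $x\sim y$ for neighbors.
On the bosonic Fock space over $\ell^2(\Lambda)$ we consider
\beq\label{ham}
H=-\sum_x\sum_{y\sim x}a_x^*a_y+U,\qquad U=\sum_x\Big\{(v_x+\kappa)n_x+\frac g2n_x(n_x-1)\Big\},
\eeq
with $n_x=a_x^*a_x$ and $g>0$. The $v_x$ are independent centered Gaussians of fixed variance
$\sigma^2>0$, and $-\kappa$ is the chemical potential. Almost surely $H$ has a unique ground state
$\Psi\geq0$. Indeed, Perron-Frobenius applies at each particle number, and a constant shift of $v$
removes ties between different numbers. We denote the energy of $\Psi$ by $E_0$, its particle number by
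$N$, and its one-particle density matrix by $\gamma(x,y)=\langle\Psi,a_y^*a_x\Psi\rangle$. The two
largest eigenvalues of $\gamma$ are $N_0\geq N_1$.

The bound state at a very low site $x$ lies below the chemical potential by approximately
\beq
u_x:=-v_x-\kappa+2d/\kappa .
\eeq
We put $w_x=\max\{u_x,0\}$ and call $x$ a {\it well} if $w_x>0$. Let
\beq\label{scales}
p:=\PP(w_0>0),\qquad s:=\frac{\sigma^2}\kappa,\qquad R:=\frac{2\ln g^{-1}}{\ln\kappa},\qquad
\rho_*:=\frac{s}{gR^d}.
\eeq
Thus $s$ is the typical depth of a well, and $\kappa^{-R}=g^2$. Let $G$ be the graph in which two
wells are joined if $|x-y|\leq R$. We write $x\leftrightarrow y$ if $x$ and $y$ belong to the same
cluster of $G$.

All limits in this paper are taken in the order
\beq\label{limit}
\text{first }L\to\infty,\qquad\text{then }g\to0,\ \kappa\to\infty\ \text{ with }\ pR^d\to\eta\in(0,\infty).
\eeq
Here $X\to0$ means $\lim_g\limsup_L|X|=0$. Since $\ln p\sim-\kappa^2/2\sigma^2$, we have
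$\kappa^2\sim2d\sigma^2\ln\ln g^{-1}$, which gives \eqref{rhostar}. We shall often use that
$\kappa^C$, $R^C$ and $e^{CR}$ are all $g^{o(1)}$.

The {\it Gilbert graph} has as vertices a Poisson process of intensity $\eta$ in $\R^d$, two points
being joined if their $\ell^1$ distance is at most $1$. Let $\theta(\eta)$ be the probability that an
added point lies in an infinite cluster, and $\eta_c=\inf\{\eta:\theta(\eta)>0\}$. Then
$0<\eta_c<\infty$ for $d\geq2$, while $\eta_c=\infty$ for $d=1$.

\begin{Theorem}[Condensate fraction]\label{thm1}
Let $\eta\neq\eta_c$. In the limit \eqref{limit},
\beq
\frac{N}{\rho_*L^d}\to\eta,\qquad\frac{N_0}N\to\theta(\eta),\qquad\frac{N_1}N\to0
\qquad\text{in probability.}
\eeq
\end{Theorem}

\begin{Theorem}[Density matrix]\label{thm2}
Let $\eta\neq\eta_c$. In the limit \eqref{limit},
\beq\label{structure}
s^{-2}\sum_{x\in Q,\,y\in Q'}\Big|\,g\gamma(x,y)-\sqrt{w_xw_y}\,\one(x\leftrightarrow y)\Big|^2\to0
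\eeq
in probability, uniformly over all pairs of boxes $Q,Q'\subset\Lambda$ with sides at most $R$.
\end{Theorem}

A cube of side $R$ contains $\eta+o(1)$ wells on average, so \eqref{structure} determines the
individual matrix elements between wells. The distance between $Q$ and $Q'$ may be of order $L$.

\subsection{Remarks}
1. A well holds about $w_x/g$ particles, and the tunnelling amplitude over a distance $r$ is about
$\kappa^{-r}$. Up to factors $g^{o(1)}$, the Josephson energy of two wells is therefore
$\kappa^{-r}/g$, and their charging energy is $g$. The two agree at $r=R$. This is the familiar
criterion for a single junction \cite{Leg}. The bound of \cite{SYZ}, an energy error divided by a
spectral gap, does not resolve such small energies, and it degenerates as $L\to\infty$.

2. For $\eta<\eta_c$ we prove that the condensate fraction tends to zero with $g$. We do not prove
that it vanishes exactly at fixed $g$. For the same reason the theorems say nothing about critical
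exponents at fixed $g$, or about the one-dimensional transition of \cite{GS}. We also use that
Gaussian wells are single sites. The continuum model with Poisson scatterers is not covered.

\section{Networks of Wells}

In this section $v$ is fixed. We also fix $0<\eps<1/2$ and an integer $D$. Constants $C,c$ may depend
on $d,\sigma,\eps,D$, and all estimates are uniform in $L$, in $v$, and in the network defined next.

A site $x$ is {\it tame} if $-v_z-\kappa\leq e^{|x-z|/4}$ for all $z\in\Lambda$. A {\it network}
consists of a set $W$ of wells and a set of {\it links}. The wells have $w_i>\eps s$ and mutual
distances at least $3$. A link is a self-avoiding lattice path of length at most $(1-\eps)R$ whose
two ends, and no other sites, lie in $W$. We require:
\begin{itemize}
\item[(N1)] each link meets at most $D$ other links;
\item[(N2)] $|v_y|\leq\sqrt\kappa$ for all neighbors $y$ of sites of $W$;
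\item[(N3)] the sites of $W$, their neighbors and the sites on links are tame and have $v\leq2\kappa$.
\end{itemize}
The set of sites in (N3) is denoted by $\Sigma$. Put
\[
t_0=\kappa^{-2},\qquad T=t_0\lfloor g^{-1+\eps}/t_0\rfloor,\qquad M=\lfloor g^{-\eps/10}\rfloor .
\]
The $k$-th {\it window} is the time interval $[kT,(k+1)T)$. The space-time graph $\mathcal G$ has
vertices $(i,k)$ with $i\in W$, $|k|\leq L$. It has a {\it vertical} bond between $(i,k-1)$ and
$(i,k)$, and a {\it horizontal} bond between $(i,k)$ and $(j,k)$ for each link between $i$ and $j$.

Let $F$ be a set of oriented bonds with weights $\lambda_b>0$. A {\it flow} is an element $m$ of
$\{0,\dots,M\}^F$, and $\dv m$ is its outflow minus its inflow at each vertex. Define
\beq\label{flows}
\Omega(m)=\prod_{b\in F}\lambda_b^{m_b},\qquad Z(q)=\sum_{\dv m=q}\Omega(m).
\eeq
A bond is {\it $r$-open} if it lies in $F$ and $r\leq m_b\leq M-r$.

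A random set $B$ is {\it $\alpha$-sparse} if $\PP(S\subset B)\leq\alpha^{|S|}$ for every set $S$. It is
{\it negligible} if this holds with $\alpha\to0$ as $g\to0$. The union of two $\alpha$-sparse sets is
$2\sqrt\alpha$-sparse. Moreover, suppose that two index sets are related so that every index has at
most $C$ partners. Then the set of partners of an $\alpha$-sparse set is $C\alpha^{1/C}$-sparse. Both
facts follow from a union bound.

\begin{Theorem}[Reduction to flows]\label{red}
For every network there are random data $(F,\lambda,q)$ and a random flow $m$ with the following
properties.
\begin{itemize}
\item[(a)] Given the data, $m$ has the law $\Omega(m)/Z(q)$ on $\{\dv m=q\}$.
\item[(b)] The set of bonds of $\mathcal G$ that are not $3$-open is negligible.
\item[(c)] For distinct $x,y\in W$, with $Z=Z(q)$ and $Z_\pm=Z\big(q\pm(\delta_{(x,0)}-\delta_{(y,0)})\big)$,
\beq\label{redbound}
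g\gamma(x,y)\geq(1-o(1))\sqrt{w_xw_y}\;\E\Big[\frac{\sqrt{Z_+Z_-}}Z\Big].
\eeq
\end{itemize}
\end{Theorem}

\subsection{The Path Measure}

Let $t_-=-LT$ and $t_+=(L+1)T$. By the Feynman-Kac formula,
\[
\Psi(X(t_-))\Psi(X(t_+))\exp\Big(-\int_{t_-}^{t_+}(U-E_0)\,dt\Big)\,dX
\]
is a probability measure on trajectories of $N$ labelled particles. Here $dX$ sums over initial
positions and sequences of nearest neighbor jumps, and integrates over the jump times.

We cut the trajectories at their visits to $W$ and forget the labels. What remains are the
occupation numbers $n_i(t)$, $i\in W$, and an unordered set of {\it excursions} outside $W$. An
excursion that leaves $i$ at time $t$ can be assigned to any of $n_i(t^-)$ particles. Hence the
density of this configuration is
\beq\label{density}
\prod_{\text{departures }(i,t),\ i\in W}n_i(t^-)\ \exp\Big(-\int U\,dt\Big),
\eeq
times a factor that depends only on the {\it boundary data}, by which we mean the numbers
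$n_i(t_\pm)$ and the excursions that reach the times $t_\pm$. For distinct $x,y\in W$, $\gamma(x,y)$ is
the total mass, with the same density, of the configurations with one additional jump from $x$ to $y$
at time $T/2$. This jump counts as a departure.

The logarithm of the contribution to \eqref{density} of one well $i$ in one window, with occupation
$n(t)$ and a given set of departure times $t$, is
\[
\mathcal W(n)=\sum_t\ln n(t^-)-\int\Big\{(v_i+\kappa)n+\frac g2n(n-1)\Big\}dt .
\]
If there are at most $CT/g$ departures, $n\geq\eps s/2g$ and $|\zeta|\leq CM$, then
\beq\label{expand}
\mathcal W(n+\zeta)=\mathcal W(n)+\ell_i(\zeta)+O(g^{\eps/2}),\quad
\ell_i(\zeta):=\sum_t\frac{\zeta(t^-)}{n(t^-)}-\int(v_i+\kappa+gn)\zeta\,dt,
\eeq
because the error is at most $CM^2gT/s^2$. The linear term $\ell_i$ may be large over a whole
window. We shall only need to bound it over short times.

\subsection{Occupation Numbers}

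Divide each window into intervals $I$ of length $t_0$. A site $x\in\Sigma$ is {\it regular} in a
window if for each of these intervals
\beq\label{R1}
\#\{\text{jumps from or to $x$ during }I\}+\int_In_x\,dt\leq C_0t_0/g
\eeq
and, in case $x\in W$,
\beq\label{R2}
\int_I\Big(n_x+\kappa^{-2}\sum_{y\sim x}n_y\Big)dt\geq t_0\big(w_x-\kappa^{-5/4}\big)/g .
\eeq
If $i\in W$ and its neighbors are regular, then at all times in the window
\beq\label{occupied}
w_i-2\kappa^{-5/4}\leq gn_i(t)\leq C .
\eeq

\begin{Lemma}\label{lem:reg}
For a suitable constant $C_0$ and small $g$, the set of pairs $(x,k)$ such that $x\in\Sigma$ is not
regular in window $k$ is $\exp(-g^{-1/2})$-sparse.
\end{Lemma}

\begin{proof}
If $O_I\leq H-E_0$ for each interval $I$, the time ordered product satisfies
\beq\label{FK}
\Big\langle\Psi,\prod_Ie^{-t_0(H-E_0-O_I)}\Psi\Big\rangle\leq1 .
\eeq
We obtain suitable operators $O_I$ by removing and by adding particles.

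Let $B\subset\Sigma$, $\xi_x=e^{-\operatorname{dist}(x,B)}$ and $\chi_x=(1-\xi_x)^{1/2}$. Let $H^\chi$
arise from the normal ordered $H$ by the substitution $a_x\to\chi_xa_x$. The expectation of $H^\chi$
in any state is the expectation of $H$ in its localization by $\chi$ (see, e.g., \cite{Lew}). Hence
$H^\chi\geq E_0$. Since $0\leq1-\chi_x\chi_y\leq C\min\{\xi_x,\xi_y\}$ for $x\sim y$ and
$1-\chi_x^4\geq\xi_x$,
\[
H-E_0\geq H-H^\chi\geq\sum_x\xi_x\Big\{\frac g2n_x^2+(v_x+\kappa-C)n_x\Big\}.
\]
Let $\mathcal T_B$ be the sum of $a_x^*a_y+a_y^*a_x$ over the lattice edges that meet $B$. Then
$\mathcal T_B\leq C\sum_x\xi_xn_x$. We minimize over each $n_x$ and use that the sites of $B$ are tame.
This gives
\[
H-E_0\geq(e-1)\mathcal T_B+\sum_{x\in B}n_x-C|B|/g .
\]
In the path measure, the first term weights each jump that meets $B$ by a factor $e$. Apply
\eqref{FK} with $B$ depending on $I$, and take $C_0$ large. By Markov's inequality, \eqref{R1} fails
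for $r$ prescribed pairs $(x,I)$ with probability at most $e^{-rt_0/g}$.

Next let $h$ be the one-particle operator in \eqref{ham}, and put
$f_i=\delta_i+\kappa^{-1}\sum_{y\sim i}\delta_y$. Then $1\leq\|f_i\|^2\leq2$ and
\beq\label{trial}
-\langle f_i,(h+gn)f_i\rangle=u_i-gn_i-\kappa^{-2}\sum_{y\sim i}(v_y+gn_y).
\eeq
At each particle number the bosonic ground state energy is also the lowest energy without symmetry
restriction. We may therefore add, by a tensor product, $j$ particles in the state $f_i/\|f_i\|$
for each $i$ in a set $B$ of sites at mutual distances at least $3$. The result is
\beq\label{add}
H-E_0\geq\sum_{i\in B}\Big\{-j\,\frac{\langle f_i,(h+gn)f_i\rangle}{\|f_i\|^2}-\frac g2j(j-1)\Big\}.
\eeq
Take $B\subset W$ and $j=\lfloor\kappa^{-5/4}/4g\rfloor$. If \eqref{R2} fails, then by (N2) the time
integral of the term in braces is at least $t_0j\kappa^{-5/4}/8=g^{-1+o(1)}$. By \eqref{FK}, $r$
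prescribed failures have probability at most $\exp(-rg^{-1+o(1)})$. A union bound over the at most
$2T/t_0$ ways in which a site can be irregular in a window completes the proof.
\end{proof}

\subsection{Tunnelling Events}

A {\it crossing} of a horizontal bond is an excursion that follows its link, in either direction,
and lies within its window.

\begin{Lemma}\label{lem:cross}
The set of horizontal bonds that have fewer than $M^5$ crossings in each of the two directions is
negligible.
\end{Lemma}

\begin{proof}
By Lemma \ref{lem:reg}, the set of bonds with an irregular site on the link or next to one of its ends
is negligible, since a link has only $O(R)$ such sites. It remains to bound the probability of the
event that all bonds in a set $S$ have few crossings and no such irregular site. By (N1) we may
assume, at the cost of a fixed factor in $|S|$, that the links of $S$ in any one window are disjoint.

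Consider a bond of $S$ with ends $i,j$. Insert a crossing from $i$ to $j$ that departs at time $t$,
and a crossing from $j$ to $i$ that departs at time $t'$. Let $t$ and $t'$ lie in the first half of
the window, and let all holding times at intermediate sites lie in $[1/\kappa,2/\kappa]$. Nothing
changes outside the window. We estimate the factor by which \eqref{density} changes.

The two new departures contribute at least $g^{-2+o(1)}$, by \eqref{occupied}. The integral over each
holding time contributes at least $c/\kappa$, by (N3) and \eqref{R1}. Each crossing thus gives at least
$(c/\kappa)^{(1-\eps)R}=g^{2-2\eps+o(1)}$. To the wells we apply \eqref{expand}. By \eqref{R1} and
\eqref{occupied}, $|\ell_i(\one_J)|\leq C(|J|+t_0)/s$ for every interval $J$. This is $O(R)$ if $J$ is
the duration of a new crossing. Hence the wells contribute
\[
\exp\big(\Phi(t)-\Phi(t')+O(R)\big),\qquad\Phi(t):=\ell_j(\one_{(t,\infty)})-\ell_i(\one_{(t,\infty)}).
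\]
Whatever the function $\Phi$ is, the Schwarz inequality gives
$\iint e^{\Phi(t)-\Phi(t')}dt\,dt'\geq(T/2)^2$. The integrated factor is therefore at least
\[
g^{-2}\cdot g^{4-4\eps}\cdot g^{-2+2\eps}\cdot g^{o(1)}=g^{-2\eps+o(1)}.
\]
The insertions at different bonds of $S$ do not interact. In the resulting configuration there are at
most $M^{10}\leq g^{-\eps}$ candidates for the inserted pair at each bond. As the total mass is one,
the event has probability at most $g^{(\eps-o(1))|S|}$.
\end{proof}

\subsection{Proof of Theorem \ref{red}}

We hide a few particles on each bond and condition on everything else.

\subsubsection{Marking}
Orient the vertical bonds upwards, and for the moment take each horizontal bond with both
orientations. Draw independent uniform variables $m'_b\in\{0,\dots,M\}$.

For the vertical bond that enters $(i,k)$ put $m_b=m'_b$ and $c_b=n_i(kT)-m_b$. For an oriented
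horizontal bond put $m_b=m_b'$ if it has at least $M$ crossings in its direction, and $m_b=0$
otherwise. Then mark a uniformly chosen ordered $m_b$-tuple of these crossings, and let $c_b$ be the
number that remain unmarked.

Record the boundary data, the unmarked excursions and all $c_b$. In window $k$ write
$n_i=\bar n_i+\zeta_i$. Here $\zeta_i$ starts from the value $m_b$ of the entering vertical bond (zero
if $k=-L$), and changes only at the departures and arrivals of marked crossings. Then $\bar n_i$ is
determined by the record, and $|\zeta_i|\leq CM$.

Call the vertex $(i,k)$ {\it sound} if $g\bar n_i\geq w_i-3\kappa^{-5/4}$ throughout the window and
there are at most $C_0T/g$ unmarked departures. Call an oriented bond {\it active} if both its ends are
sound and, in the horizontal case, $c_b\geq M^4$. If both orientations qualify, only one is declared
active, by a fixed rule. These notions depend on the record alone. We add to the record the values
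$m_b$ and the marked crossings of all bonds that are not active.

\subsubsection{The Conditional Law}
The remaining variables are the $m_b$ and the marked crossings of the active bonds. Every choice of
them gives a configuration with the same record, provided that the occupation numbers match at the
end of each window. This condition prescribes $\dv m$.

Their conditional density is \eqref{density} times the probability of the marking. For an active
horizontal bond the latter is a constant times
\[
\frac{c_b!}{(c_b+m_b)!}=c_b^{-m_b}\,e^{O(M^{-2})}.
\]
At each sound vertex apply \eqref{expand} with $n=\bar n_i$ and the unmarked departures. The linear
term $\ell_i(\zeta_i)$ is a sum of one term for each marked crossing and one term proportional to the
vertical $m_b$. A marked departure contributes $\bar n_i(t^-)(1+O(Mg/s))$. Outside $W$, the energy is a
sum over the marked crossings, apart from their mutual interaction. By (N1) that interaction is
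$O(gTM^2)$ per bond.

The density is therefore a product of one factor for each marked crossing, one factor
$\lambda_b^{m_b}$ for each vertical bond, and $\prod_ae^{V_a}$, where $a$ runs over the sound vertices.
The factor for a marked crossing is a function of that crossing which the record determines. The
remainder $V_a$ depends on the variables of a set $\mathcal B(a)$ of bonds, namely those at $a$ and
those of the same window whose links meet a link at $a$. For small $g$,
\[
|V_a|\leq\alpha:=g^{\eps/10}.
\]

We remove the remainders exactly by the device of \cite{ES}. {\it Pin} each sound vertex $a$
independently with probability $1-e^{-\alpha-V_a}\leq2\alpha$. Add to the record the pinned vertices
$a$ and the variables of the bonds in their sets $\mathcal B(a)$. An unpinned vertex now contributes
the constant $e^{V_a}e^{-\alpha-V_a}$, and a pinned vertex contributes a function of the record.

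Let $F$ consist of the active bonds whose variables are still unrecorded. Integration over the marked
crossings of $b\in F$ gives a factor $\lambda_b^{m_b}$. The joint law of the record $\mathcal D$ and of
$m$ thus has the form
\beq\label{joint}
\mu(d\mathcal D)\,\Omega(m)\,\one(\dv m=q),
\eeq
with $F,\lambda,q$ determined by $\mathcal D$. This proves (a).

By \eqref{occupied}, $(i,k)$ is sound if $i$ and its neighbors are regular. A horizontal bond with
sound ends and at least $M^5$ crossings in some direction has an active orientation. The pinned set is
$2\alpha$-sparse, and $\{b:m'_b\notin[3,M-3]\}$ is $(6/M)$-sparse. Hence (b) follows from Lemmas
\ref{lem:reg} and \ref{lem:cross}.

\subsubsection{The Density Matrix}
Apply the same marking and pinning to the configurations that represent $\gamma(x,y)$, and count the
additional jump as part of $\zeta_x$ and $\zeta_y$. Keep only the records in which $(x,0)$ and $(y,0)$
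are sound and unpinned. The bound $|V_a|\leq\alpha$ persists, and the additional jump enters only the
remainders of these two vertices. We obtain \eqref{joint} again, with the same $\mu$ and $\Omega$,
except that $q$ becomes $q-\delta_{(x,0)}+\delta_{(y,0)}$ and there is an extra factor
\[
\bar n_x(T/2)\,e^{\Phi},\qquad\Phi=\ell_y(\one_{(T/2,\infty)})-\ell_x(\one_{(T/2,\infty)}).
\]
The law of the record in the original measure is $Z\mu(d\mathcal D)$. With expectations restricted to
the records that we kept, it follows that
\[
\gamma(x,y)\geq\E\big[\bar n_xe^{\Phi}Z_-/Z\big],\qquad
\gamma(y,x)\geq\E\big[\bar n_ye^{-\Phi}Z_+/Z\big].
\]
For the other records $Z_\pm=0$, because $(x,0)$ or $(y,0)$ meets no bond of $F$. Now use
$\gamma(x,y)=\gamma(y,x)$ and the arithmetic-geometric mean inequality. The factor $e^\Phi$ cancels.
Since $\kappa^{-5/4}=o(\eps s)$, soundness gives \eqref{redbound}. \qed

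\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

\subsection{The Density}

Put $\varphi_x=(g\gamma(x,x))^{1/2}$.

\begin{Lemma}\label{lem:dens}
$\E|\varphi_0^2-w_0|=o(sp)$. In particular, for any given set $B$ of $O(R^d)$ sites,
\beq\label{dens}
s^{-1}\sum_{x\in B}|\varphi_x^2-w_x|\to0\quad\text{in probability.}
\eeq
\end{Lemma}

\begin{proof}
The inequality $\langle a_x\Psi,(H-E_0)a_x\Psi\rangle\geq0$ reads
\beq\label{second}
(v_x+\kappa)\langle n_x\rangle+g\langle n_x(n_x-1)\rangle\leq\sum_{y\sim x}\gamma(x,y).
\eeq
By the Schwarz inequality $\varphi$ is a subsolution, as in \cite{HO}:
\beq\label{sub}
(v_x+\kappa-g+\varphi_x^2)\varphi_x\leq\sum_{y\sim x}\varphi_y .
\eeq
Applied at a maximum point of $z\mapsto2^{-|x-z|}\varphi_z$, this gives
$\varphi_x^2\leq\max_z4^{-|x-z|}(4d+1+|v_z|)$. Hence every moment of $\varphi_x$ is uniformly bounded.

Call $z$ {\it low} if $v_z<-0.9\kappa$. This has probability $p^{0.81+o(1)}$, and all wells are low.
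If $x$ is not low, then
\beq\label{contract}
\varphi_x\leq\beta\max_{y\sim x}\varphi_y,\qquad\beta:=40d/\kappa .
\eeq
Iterating until a low site is reached, we get $\varphi_x^2\leq\sum_{z\text{ low}}\beta^{2|x-z|}\varphi_z^2$.
By translation invariance,
\beq\label{notlow}
\E[\varphi_0^2;\,0\text{ not low}]\leq C\beta^2\,\E[\varphi_0^2;\,0\text{ low}].
\eeq

Suppose now that $z$ is the only low site within distance $r\geq3$ of $z$, and let $\varphi^*$ be the
maximum of $\varphi$ on that ball. By \eqref{contract},
$\varphi\leq\beta^2\varphi_z+\beta^{r-2}\varphi^*$ at distance $2$ from $z$. We insert this into
\eqref{sub} at the neighbors of $z$, and the result into \eqref{sub} at $z$. This yields
\beq\label{isolated}
(\varphi_z^2-u_z-b_z)\varphi_z\leq\beta^{r-2}\varphi^*,\qquad
b_z:=g-\frac{2d}\kappa+\sum_{y\sim z}\frac{1+2d\beta^2}{v_y+\kappa-1}.
\eeq
Here $|b_z|\leq3\beta$, and $b_z=o(s)$ if $|v_y|\leq\sqrt\kappa$ for all $y\sim z$.

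Take $z=0$ and $r=\lceil\kappa^2\rceil$. The event that $0$ and a second site of the ball are both low
has probability at most $p^{1.62-o(1)}$. By H\"older's inequality it contributes $o(sp)$ to
$\E\varphi_0^2$. If $0$ is the only low site of the ball, \eqref{isolated} gives
\[
\varphi_0^2\leq w_0+|b_0|\,\one(u_0>-3\beta)+(\beta^{r-2}\varphi^*)^{2/3}.
\]
The last term has expectation $O(p^2)$. The middle term has expectation $o(sp)$, since $b_0$ is
independent of $u_0$ and $\PP(u_0>-3\beta)=O(p)$ by \eqref{tail}. Together with \eqref{notlow}, this
shows $\E(\varphi_0^2-w_0)_+=o(sp)$.

Conversely, \eqref{trial} and \eqref{add} with $B=\{0\}$ and $j=1$ give
$u_0\leq\varphi_0^2+\kappa^{-2}\sum_{y\sim0}(v_y+\varphi_y^2)$. Hence
$\E(w_0-\varphi_0^2)_+\leq C\kappa^{-2}p=o(sp)$.
\end{proof}

\subsection{Choice of Parameters}\label{ss:par}

Let $G^\pm$ be the graph with vertex set $\{x:u_x>\mp\eps s\}$ in which vertices at distance at most
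$(1\pm\eps)R$ are joined. Then $G^-\subset G\subset G^+$. A vertex of $G^-$ is {\it long} if its cluster
in $G^-$ contains a vertex at sup-distance at least $KR$ from it.

Fix $\delta>0$ and the boxes $Q,Q'$. We choose $\eps$ small, then $K$ large, then $D$ large, and take
the limit \eqref{limit} last. By Appendix 2, the following holds with probability at least $1-\delta$:
\begin{itemize}
\item[(S)] Every well in $Q\cup Q'$ is a vertex of $G^-$. If it is not long, its clusters in $G^-$,
$G$ and $G^+$ coincide. If $\eta<\eta_c$, none of these wells is long.
\end{itemize}

For each edge of $G^-$ fix a shortest lattice path between its ends. Those paths that contain no third
vertex of $G^-$ serve as links. By induction on the distance, vertices that are connected in $G^-$
within a box are also connected by links within that box.

Call a box {\it proper} if
\begin{itemize}
\item all sites within distance $1$ of it are tame and have $v\leq2\kappa$;
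\item it contains at most $D$ vertices of $G^+$;
\item each of these has $|v|\leq\sqrt\kappa$ on its neighbors, and distance at least $3$ from all other
vertices of $G^+$.
\end{itemize}
By \eqref{tail} and Appendix 2, the probability that a box of side $O(KR)$ is proper can be made as close
to one as we wish. Let $\hat Q$ be the cube of side $(2K+10)R$ concentric with $Q$, and define $\hat Q'$
in the same way.

\subsection{Upper Bound}

\begin{Lemma}\label{lem:upper}
Assume {\rm(S)} and that $\hat Q$ is proper. Outside an event of probability $o(1)$ we have
$g\gamma(x,y)\leq g^{\eps/20}$ for all wells $x\in Q$, $y\in Q'$ such that $x$ is not long and
$x\not\leftrightarrow y$.
\end{Lemma}

\begin{proof}
With probability $1-o(1)$ the following hold on $\hat Q\cup\hat Q'$. First, $v\geq-2\kappa$, and
$\varphi\leq1$ by \eqref{dens}. Second, low sites have mutual distances at least $\sqrt R$, since the
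expected number of violations is $R^{d(1.5-1.62+o(1))}$. Third, each site with $u_z>-3\beta-s$ has
$|v|\leq\sqrt\kappa$ on its neighbors, since the expected number of such sites is $O(1)$.

If $z$ is low but not a vertex of $G^+$, it follows that $u_z+b_z\leq-\eps s/2$. Then \eqref{isolated},
with $r=\lfloor\sqrt R\rfloor-1$, gives $\varphi_z\leq(2\beta)^r\varphi^*$. At a site that is not low the
same holds with $r=1$, by \eqref{contract}.

Let $A$ be the set of sites within distance $(1+\eps)R/2$ of the cluster of $x$. By (S), $y\notin A$.
Both ends of any lattice edge leaving $A$ are at distance at least $(1+\eps)R/2-1$ from all vertices of
$G^+$. Iteration of the preceding bounds shows that at these sites
\[
\varphi^2\leq(2\beta)^{(1+\eps)R-2}\leq g^{2+\eps}.
\]
Write $H=H_A+H_{A^c}-\mathcal T$, where $\mathcal T$ is the hopping across the boundary of $A$. Let $E_A$
and $E_{A^c}$ be the ground state energies of the two parts. A product of ground states with definite
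particle numbers shows that $E_0\leq E_A+E_{A^c}$. Hence
\beq\label{cut}
\langle H_A-E_A\rangle\leq\langle\mathcal T\rangle\leq g^{1+\eps-o(1)}.
\eeq

Let $\nu_A$ be the particle number of the ground state of $H_A$, and $\Delta_A$ the least excitation
energy at any other particle number. Since $v\geq-2\kappa$, we have $\nu_A\leq C\kappa|A|/g$. Add a
constant $t$ to $v$ on $A$. Each value of $\nu_A$ is taken on an interval of $t$, and $\Delta_A$ is at
least the distance from $t$ to the ends of that interval. The mean of $v$ over $A$ has density at most
$|A|^{1/2}/\sigma$ and is independent of the deviations from it. Therefore
\[
\PP\big(\Delta_A<g^{1+\eps/2},\ \nu_A\leq C\kappa|A|/g\big)\leq g^{\eps/2-o(1)}
\]
for each fixed $A$. The possible sets $A$ are determined by at most $D$ sites of $\hat Q$, so there are
only $g^{o(1)}$ of them. We may thus assume $\Delta_A\geq g^{1+\eps/2}$.

Let $P$ be the projection onto $\sum_{z\in A}n_z\neq\nu_A$. By \eqref{cut}, $\|P\Psi\|^2\leq g^{\eps/3}$. The
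vectors $a_x(1-P)\Psi$ and $a_y(1-P)\Psi$ are orthogonal, so
\[
\gamma(x,y)\leq\|a_xP\Psi\|\,\|a_y\Psi\|+\|a_x\Psi\|\,\|a_yP\Psi\| .
\]
For $z=x,y$ we have $\|a_zP\Psi\|^2\leq\langle n_z^2\rangle^{1/2}\|P\Psi\|$, and
$g^2\langle n_z^2\rangle\leq C\kappa$ by \eqref{second}. Hence $g\gamma(x,y)\leq C\kappa^{1/4}g^{\eps/12}$.
\end{proof}

\subsection{Lower Bound}

For a vertex $x$ of $G^-$ put $\psi_x=(g/w_x)^{1/2}a_x\Psi$. By \eqref{dens}, $\|\psi_x\|=1+o(1)$ for all
vertices in a given set of $O(R^d)$ sites, with probability $1-o(1)$. Thus $g\gamma(x,y)/\sqrt{w_xw_y}$ is
close to $1$ exactly when $\|\psi_x-\psi_y\|$ is small.

\subsubsection{Small Clusters}\label{ss:small}
Let $\hat Q$ be proper, and let $x\in Q$ be a vertex of $G^-$ that is not long. Its cluster in $G^-$ is a
network, with $D^2$ in place of $D$. For the ends $i,j$ of a link, apply Lemma \ref{lem:flow} to the fixed
path that consists of the bond from $(i,0)$ to $(j,0)$, with $\mathcal N=1$. By Theorem \ref{red},
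$\langle\psi_i,\psi_j\rangle\geq1-o(1)$. The cluster has at most $D$ vertices, so
$\|\psi_x-\psi_y\|=o(1)$ for all $y$ in it.

\subsubsection{Long Vertices}

\begin{Lemma}\label{lem:lower}
Let $\eta>\eta_c$. With probability at least $1-C_d\delta$, all long vertices $x\in Q$, $y\in Q'$ satisfy
$x\leftrightarrow y$ and $\|\psi_x-\psi_y\|^2\leq C_d\delta$. Here $C_d$ depends only on $d$.
\end{Lemma}

\begin{proof}
{\it Blocks.} Cut $\Lambda$ into blocks with sides $\lceil KR\rceil$ or $\lceil KR\rceil+1$, indexed by
$(\Z/L'\Z)^d$. Distances between blocks are sup-distances of their indices. Let $\hat z$ be the union of
the blocks within distance $4$ of $z$. Call $z$ {\it good} if $\hat z$ is proper, $z$ contains a long
vertex, and all long vertices in the blocks within distance $1$ of $z$ are connected in $G^-$ within
$\hat z$. By Appendix 2, the set of blocks that are not good is $\alpha_0$-sparse, where $\alpha_0$ is as
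small as we wish for $K$ and $D$ large and $g$ small.

The vertices of $G^-$ and the links that lie in $\hat z$ for some good $z$ form a network, with $17^dD^2$
in place of $D$. We apply Theorem \ref{red} to it. Consider first two blocks on a coordinate line, say
$0$ and $le_1$ with $0\leq l\leq L'/2$, and distinct long vertices $x,y$ in them. We work in the plane
$\Pi=(\Z/L'\Z)^2$ of blocks spanned by $e_1$ and $e_2$. For the rest of this proof, constants $C$ are
absolute.

\smallskip
{\it Routes.} A {\it route} $\Gamma=(X,Y)$ is a pair of independent copies of the random sequence of
Lemma \ref{lem:route}, independent of everything else. Its {\it trace} is the path in $\Pi$ from $0$ to
$le_1$ through the points $(j,X_j)$, $(j+1,X_j)$, $(j+1,X_{j+1})$, $0\leq j<l$. The sequence $Y$ selects
the windows. To a block $z$ we attach the bonds of $\mathcal G$ with both ends in
$\hat z\times\{Y_{z_1}-1,Y_{z_1},Y_{z_1}+1\}$. Let $B_r(m,Y)$ be the set of $z\in\Pi$ that are not good, or
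have an attached bond that is not $r$-open. For two routes put
\[
B_r(m)=B_r(m,Y)\cup B_r(m,Y').
\]
For fixed routes, Theorem \ref{red}(b) shows that $B_3(m)$ is $\alpha_1$-sparse under the joint law of
$v$, the data and $m$, with $\alpha_1$ as small as we wish.

Take the components of $B_1(m,Y)$, with respect to steps of sup-length $1$, that meet the trace. Let $B^\Gamma$
be their union. We say that $\Gamma$ {\it succeeds} if some nearest neighbor path from $0$ to $le_1$ avoids
$B^\Gamma$ and uses only blocks on the trace or at distance $1$ from $B^\Gamma$. Such a path avoids all of
$B_1(m,Y)$.

The exterior boundary of a finite $*$-connected subset of $\Z^2$ is connected \cite{Tim}. After lifting to
$\Z^2$, we can therefore lead the trace around the components it meets, unless some component contains or
surrounds an endpoint, or has at least $L'/2$ blocks. Thus $\Gamma$ fails with probability at most
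\beq\label{fail}
\sum_{k\geq1}(C\alpha_1)^k+L'^2(C\alpha_1)^{L'/2}\leq C\alpha_1 .
\eeq

If $\Gamma$ succeeds, take the first admissible path of blocks in a fixed order. Fix a long vertex in each good
block. Join $x$, the fixed vertices of the successive blocks, and $y$ by fixed chains of links within the sets
$\hat z$. In leaving $z$ use the window $Y_{z_1}$, and then at most one vertical bond. After erasing loops we
obtain a path $\pi(m,\Gamma)$ of $1$-open bonds from $(x,0)$ to $(y,0)$. It uses only bonds attached to
the blocks of the chosen path, and it depends on $m$ only through $B^\Gamma$.

\smallskip
{\it Counting.} Given two routes, call a set of blocks {\it shared} if it comes within distance $8$ of both
traces and contains a block $z$ with $|Y_{z_1}-Y'_{z_1}|\leq10$. Split a set $B\subset\Pi$ into {\it islands},
its components with respect to steps of length at most $10$. Let $J(B)$ be the total size of its shared islands.
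Then $J$ is increasing in $B$. We claim that for each flow $m^-$ the equations
\beq\label{pair}
m=m^-+\pi(m',\Gamma'),\qquad m'=m^-+\pi(m,\Gamma)
\eeq
have at most $4^{J(B_2(m^-))}$ solutions $(m,m')$.

For any solution, $m$ and $m'$ differ from $m^-$ by at most $1$ on each bond. So $B_1(m,Y)$ and $B_1(m',Y')$ are
contained in $B_2(m^-)$. Hence $\pi(m,\Gamma)$ is determined by the part of $B_1(m,Y)$ that lies in islands of
$B_2(m^-)$ meeting the trace of $\Gamma$. Let $z$ be a block of such an island that belongs to exactly one of
$B_1(m,Y)$ and $B_1(m^-,Y)$. Then $\pi(m',\Gamma')$ uses a bond attached to $z$. So the path of blocks chosen for
$\Gamma'$ contains a block $z'$ within distance $8$ of $z$ such that $|Y_{z_1}-Y'_{z'_1}|\leq2$. This block lies on
the trace of $\Gamma'$, or next to a component of $B_1(m',Y')$ that meets this trace. In both cases the island of
$z$ is shared. Consequently there are at most $2^{J(B_2(m^-))}$ possibilities for $\pi(m,\Gamma)$. The same holds
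for $\pi(m',\Gamma')$, which proves the claim.

\smallskip
{\it The second moment.} Put $\Delta_j=|X_j-X'_j|+|Y_j-Y_j'|$. A shared island of $k$ blocks comes within distance
$9$ of some $(j,X_j)$ with $\Delta_j\leq Ck$. For given $j$ and $k$ there are at most $C^k$ possible such islands.
We sum over families of disjoint islands and use sparseness. For fixed routes and small $\alpha_1$ this gives
\[
\E\,4^{J(B_3(m))}\leq\exp\Big(\sum_{j=0}^l\ \sum_{k\geq\max\{1,\Delta_j/C\}}(C\alpha_1)^k\Big)
\leq\exp\Big(C\sqrt{\alpha_1}\sum_{j=0}^le^{-\Delta_j}\Big).
\]
By Lemma \ref{lem:route}, the average of the right side over the routes is at most $1+C\sqrt{\alpha_1}$, uniformly
in $l$.

Let $\mathcal A$ be the set of flows with $\dv m=q$ and $\E_{\Gamma,\Gamma'}4^{J(B_3(m))}\leq1+\delta$. Let
$\mathcal A_\Gamma$ consist of those $m\in\mathcal A$ for which $\Gamma$ succeeds. These sets do not depend on the
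choice of $x$ and $y$ in the two blocks. By \eqref{fail} and Markov's inequality,
$\PP(m\in\mathcal A_\Gamma)\geq1-\delta^2$ for small $\alpha_1$. Hence, with probability at least $1-\delta$ in $v$,
\beq\label{quenched}
\PP(m\in\mathcal A_\Gamma\mid v)\geq1-\delta .
\eeq

Suppose that \eqref{pair} has a solution with $m\in\mathcal A$ for some pair of routes. For this $m$ we have
$B_2(m^-)\subset B_3(m)$ for {\it all} pairs of routes. So the hypothesis of Lemma \ref{lem:flow} holds with
$\mathcal N=1+\delta$. On the event \eqref{quenched} both blocks are good and $x\leftrightarrow y$, and
\eqref{redbound} gives
\[
\langle\psi_x,\psi_y\rangle\geq(1-o(1))(1-\delta)(1+\delta)^{-1/2}\geq1-2\delta .
\]

Finally, each of $Q$ and $Q'$ meets at most $2^d$ blocks, and any two blocks are joined by $d$ segments of coordinate
lines. The lemma follows from the triangle inequality for the vectors $\psi_x$.
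\end{proof}

\subsection{Completion of the Proofs}

Assume (S), that $\hat Q$ and $\hat Q'$ are proper, and the conclusions of the last two subsections, also with $Q$ and
$Q'$ interchanged. All this has probability at least $1-C_d\delta$. Let $x\in Q$ and $y\in Q'$ be wells. If both are
long, Lemma \ref{lem:lower} applies. Otherwise Subsection \ref{ss:small} applies if $x\leftrightarrow y$, and
Lemma \ref{lem:upper} applies if not. In every case
\[
\big|g\gamma(x,y)-\sqrt{w_xw_y}\,\one(x\leftrightarrow y)\big|\leq C_d\,\delta\sqrt{w_xw_y}.
\]
Since $g\gamma(x,y)\leq\varphi_x\varphi_y$, the pairs in which $x$ or $y$ is not a well contribute $o(1)$ to
\eqref{structure}, by \eqref{dens}. As $\E\sum_Qw_x=O(s)$ and $\delta$ was arbitrary, Theorem \ref{thm2} follows.

We turn to Theorem \ref{thm1}. Since $gN=\sum_x\varphi_x^2$, Lemma \ref{lem:dens} and the law of large numbers give
$gN/(spL^d)\to1$. This is the first assertion.

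Put $f_x=\sqrt{w_x}\,\one(x\text{ long})$. If $Q$ and $Q'$ are at sup-distance more than $KR$, then on the event
above $\sqrt{w_xw_y}\,\one(x\leftrightarrow y)=f_xf_y$. Tile $\Lambda$ by boxes with sides between $R/2$ and $R$, and put
\[
\mathcal E_{QQ'}=s^{-2}\sum_{x\in Q,\,y\in Q'}|g\gamma(x,y)-f_xf_y|^2,\qquad
\Xi_Q=s^{-1}\sum_{x\in Q}(\varphi_x^2+w_x).
\]
Then $\mathcal E_{QQ'}\leq\Xi_Q\Xi_{Q'}$. Denote averages over boxes, or pairs of boxes, by a bar. For every $a>0$,
\[
\overline{\mathcal E}\leq2\,\overline{\Xi}\cdot\overline{\Xi\,\one(\Xi>a)}+\overline{\min\{\mathcal E,a^2\}}.
\]
The $\Xi_Q$ are uniformly integrable in the limit, by Lemma \ref{lem:dens} and \eqref{tail}. So the first term is small
in probability when $a$ is large. For fixed $a$, the second term has small expectation when $\delta$ is small, because
the fraction of nearby pairs vanishes as $L\to\infty$.

Hence $g\gamma$ differs from the rank one operator $|f\rangle\langle f|$, in Hilbert-Schmidt norm, by an arbitrarily small
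multiple of $spL^d$, with probability arbitrarily close to one. The same bound holds for $|gN_0-\|f\|^2|$ and for $gN_1$. The
variables $f_x$ have a finite range of dependence, so $L^{-d}\|f\|^2\to\E f_0^2$. By \eqref{longmass}, $\E f_0^2/(sp)$ is as
close to $\theta(\eta)$ as we wish. This proves Theorem \ref{thm1}. \qed

\section{Conclusions}

For the Bose-Hubbard model with Gaussian disorder, in the thermodynamic limit followed by the limit of weak coupling, we
have shown the following.
\smallskip

\noindent 1. The one-particle density matrix is determined by a percolation problem. Wells are joined when their Josephson
energy exceeds their charging energy. Each cluster is completely coherent, and different clusters are incoherent.
\smallskip

\noindent 2. For $d\geq2$, a nonvanishing fraction of the gas condenses above the density $\eta_c\rho_*$, with $\rho_*$ given by
\eqref{rhostar}. This fraction is $\theta(\rho/\rho_*)$, and it occupies a single one-particle state. Below this density, and at
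every density of order $\rho_*$ for $d=1$, the gas is fragmented.
\smallskip

\noindent 3. Fragmentation, as predicted in \cite{Lugan}, and complete condensation, as found in \cite{SYZ}, appear in this model as
the two ends of one curve. In between, a condensate and fragments each contain a positive fraction of the particles.

\section{Appendix 1: An Inequality for Integer Flows}

Consider the flows \eqref{flows} on any finite oriented graph. For two vertices $a\neq a'$ put $Z=Z(q)>0$ and
$Z_\pm=Z(q\pm(\delta_a-\delta_{a'}))$. We identify a self-avoiding path from $a$ to $a'$ with the vector that is $\pm1$ on its
bonds, according to their orientation, and $0$ elsewhere.

\begin{Lemma}\label{lem:flow}
Let $m$ have the law $\Omega(m)/Z$ on $\{\dv m=q\}$, and let $\Gamma$ be an independent random parameter. For each $\Gamma$, and each
$m$ in some subset $\mathcal A_\Gamma$ of $\{\dv m=q\}$, let $\pi(m,\Gamma)$ be a self-avoiding path of $1$-open bonds from $a$ to $a'$.
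Suppose that for every flow $m^-$ the number of solutions $(m,m')\in\mathcal A_\Gamma\times\mathcal A_{\Gamma'}$ of \eqref{pair},
averaged over independent $\Gamma,\Gamma'$, is at most $\mathcal N$. Then
\[
\sqrt{Z_+Z_-}\geq\mathcal N^{-1/2}\,\PP(m\in\mathcal A_\Gamma)\,Z .
\]
\end{Lemma}

\begin{proof}
For a flow $m^+$ with divergence $q+\delta_a-\delta_{a'}$ let
\[
\nu(m^+)=\E_\Gamma\sum_{m\in\mathcal A_\Gamma}\Omega(m)\,\one\big(m+\pi(m,\Gamma)=m^+\big).
\]
The total mass of $\nu$ is $Z\,\PP(m\in\mathcal A_\Gamma)$. By the Schwarz inequality its square is at most
\[
Z_+\sum_{m^+}\frac{\nu(m^+)^2}{\Omega(m^+)}=Z_+\,\E_{\Gamma,\Gamma'}\sum_{m+\pi=m'+\pi'}\frac{\Omega(m)\Omega(m')}{\Omega(m+\pi)},
\]
where $\pi=\pi(m,\Gamma)$ and $\pi'=\pi(m',\Gamma')$. Put $m^-=m-\pi'=m'-\pi$. Its entries lie in $\{0,\dots,M\}$: on the bonds of
$\pi'$ we have $1\leq m'_b\leq M-1$, and on the other bonds $m_b^-=m_b$. Its divergence is $q-\delta_a+\delta_{a'}$. As $\ln\Omega$ is
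linear, the summand equals $\Omega(m^-)$. So the last display is at most $\mathcal NZ_+Z_-$.
\end{proof}

No bound on the weights $\lambda_b$ is needed, and the map $m\mapsto m+\pi(m,\Gamma)$ need not be injective.

\section{Appendix 2: Remarks on Wells, Percolation and Routes}

\subsection{Gaussian Tails}
For every fixed $t\in\R$,
\beq\label{tail}
\PP(u_0>ts)/p\to e^{-t},\qquad\E w_0\sim sp,\qquad\E w_0^2=O(s^2p).
\eeq
Hence the points $(x/R,u_x/s)$ converge to a Poisson process on $\R^d\times\R$ with intensity $\eta e^{-t}dx\,dt$. In the limit there are
almost surely no ties of distances or depths. So the restrictions of $G$ and $G^\pm$ to regions of diameter $O(R)$ converge jointly in law.
After rescaling, the limit of $G^-$ is the Gilbert graph of intensity $\eta_\eps=\eta e^{-\eps}(1-\eps)^d$.

\subsection{The Gilbert Graph}
We use two known results for the $\ell^1$ norm and $d\geq2$; see \cite{PP} and \cite[Chapters 9 and 10]{Pen}.
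\begin{itemize}
\item[(P1)] The function $\theta$ is continuous on $(\eta_c,\infty)$.
\item[(P2)] Let the intensity exceed $\eta_c$, and let $0<c<1/2$. With probability tending to one as $a\to\infty$, the Gilbert graph
restricted to a cube of side $a$ has exactly one cluster of sup-diameter at least $ca$.
\end{itemize}
If $\eta>\eta_c$, we take $\eps$ so small that $\eta_\eps>\eta_c$.

To obtain (S), consider a well in the limiting process. If its cluster in $G$ is finite, then almost surely it coincides with its clusters in
$G^\pm$ for all small $\eps$. The probability that its cluster is infinite in $G$ but not in $G^-$ tends to zero with $\eps$, by (P1). This
bounds, uniformly in $K$, the limiting probability that the first two statements of (S) fail. For fixed $K$ they concern a region of diameter
$O(R)$, so the bound carries over to small $g$. The last statement of (S) holds for large $K$, because all clusters are finite when
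$\eta<\eta_c$. In the same way, \eqref{tail} and (P1) give
\beq\label{longmass}
\lim_{\eps\to0}\lim_{K\to\infty}\lim_{g\to0}\frac{\E[w_0;\,0\text{ long}]}{sp}
=\lim_{\eps\to0}(1+\eps)e^{-\eps}\theta(\eta_\eps)=\theta(\eta).
\eeq

\subsection{Good Blocks}
Apart from tameness, the conditions on a good block $z$ depend only on the potential within distance $2$ of $\hat z$. Their probability is
close to one when $K$ and $D$ are large and $g$ is small. This follows from \eqref{tail}, from (P2), and from the fact that a large cube meets
the infinite cluster with probability close to one. Any set of blocks contains a fraction $c(d)$ of blocks for which these conditions are
independent. So the blocks that violate them form a sparse set, with as small a parameter as we wish.

It remains to treat tameness. A site $y$ with $t:=-v_y-\kappa>1$ destroys tameness only within distance $4\ln t$. It thus spoils at most
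$k(t)=C(1+\ln t)^d$ blocks. Given a set $S$ of blocks, let $k_y$ be the number of blocks of $S$ that $y$ spoils. The $k_y$ are independent, and
for each fixed $a>0$,
\[
\sum_y\E(e^{ak_y}-1)\leq C|S|\ \E\big[(KR+\ln t)^de^{ak(t)};\,t>1\big]=o(1)\,|S| ,
\]
because $t$ has density at most $C\kappa p\,e^{-\kappa t/\sigma^2}$. All blocks of $S$ are therefore spoiled with probability at most
$e^{-(a-o(1))|S|}$. The case $|S|=1$ shows that a box of side $O(KR)$ is tame with probability $1-o(1)$.

\subsection{Routes}
The following is a version of the unpredictable paths of \cite{BPP}, constructed as in \cite{HM}.

\begin{Lemma}\label{lem:route}
For every $0\leq l\leq L'/2$ there is a random integer sequence $(X_j)_{j\in\Z/L'\Z}$ with $|X_{j+1}-X_j|\leq1$ that vanishes outside $(0,l)$ and has
the following property. If $X,X',Y,Y'$ are independent copies and $\Delta_j=|X_j-X'_j|+|Y_j-Y'_j|$, then
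\[
\E\exp\Big(a\sum_{j=0}^le^{-\Delta_j}\Big)\leq1+Ca\qquad\text{for }0\leq a\leq c,
\]
with absolute constants $C,c>0$.
\end{Lemma}

\begin{proof}
Let $\xi_{r,i}$ be independent and uniform on $[-1,1]$. For $0\leq j\leq l/2$ put
\[
X_j=X_{l-j}=\Big\lfloor(1-2^{-1/4})\sum_{0\leq i<j}\ \sum_{r\geq0}2^{-r/4}\,\xi_{r,\lfloor i/2^r\rfloor}\Big\rfloor .
\]
Let $\mathcal F_j$ be generated by the variables that enter the four copies up to index $j$. For $k\geq2$ the interval $[j,j+k)$ contains a dyadic
interval of length $2^r>k/4$. Its variable is independent of $\mathcal F_j$ and enters $X_{j+k}$ with a coefficient of at least $ck^{3/4}$. Hence,
given $\mathcal F_j$, no value of $X_{j+k}$ has probability above $Ck^{-3/4}$, as long as $j+k\leq l/2$. It follows that
\[
\E\Big[\sum_{j\leq i\leq l/2}e^{-\Delta_i}\,\Big|\,\mathcal F_j\Big]\leq C\Big(1+\sum_{k\geq1}k^{-3/2}\Big)\leq C .
\]
By successive conditioning, the $n$-th moment of $\sum_{i\leq l/2}e^{-\Delta_i}$ is at most $C^nn!$. The full sum is at most twice this one, and
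the exponential series gives the claim.
\end{proof}

\end{document}
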